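\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Car}{\mathsf{C}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Global generation of the negative spin bundles\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
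\subjclass[2020]{Primary 14H10; Secondary 14G17, 14J60, 14C17}

\begin{document}

\begin{abstract}
The Theta classes $\Theta^r$ on $\Mbar_{g,n}$ are pushforwards of the top Chern classes of vector bundles on moduli spaces of $r$-spin curves. We prove that, in characteristic $p>\max(r,2g+n+1)$, the duals of these bundles become globally generated on a finite cover of the compactified moduli space. For $r=1$ it follows that the logarithmic cotangent bundle of $\Mbar_{g,n}$ is semiample. This extends Keel's semiampleness theorem from the cotangent lines to the whole bundle, and it is false in characteristic zero. For $r\geq 2$ it follows that $\Theta^r$ is, up to sign, represented by effective cycles that can be put in general position. Norbury's class $\Theta^2$ is represented by complete families of stable curves with no rational component. The main step is an extension theorem for pluricanonical forms in which only the base of the family is pulled back by Frobenius.
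\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

Some classes on $\Mbar_{g,n}$ have a more concrete meaning in positive characteristic than over the complex numbers. A multiple of the top Hodge class $\lambda_g$ is the class of the locus of curves of $p$-rank zero \cite{vdG99}. That locus contains only curves of compact type, which accounts for the vanishing of $\lambda_g$ on all other boundary strata. A second example is Keel's theorem \cite{Kee99}: the cotangent lines $\psi_i$ are nef in every characteristic, but in general they are semiample only in positive characteristic.

This paper establishes a statement of the same kind for the vector bundles behind the negative spin Witten classes. In positive characteristic we construct, on a finite cover, enough sections to generate them everywhere, including along the boundary.

\subsection*{The negative spin bundles}

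Fix $r\geq 1$, a pair $(g,n)$ with $2g-2+n>0$, and integers $0\leq a_1,\dots,a_n<r$ such that $r$ divides $2g-2+n+\sum a_i$. Let $\Mbar^{r,-1}_{g;a}$ be the moduli stack of stable pointed curves with a root
\[
L^{\otimes r}\cong \omega_{\log}^{-1}\Bigl(-\sum_i a_ix_i\Bigr),
\]
and let $f$ be its forgetful map to $\Mbar_{g,n}$. The spaces $H^1(C,L)$ form a vector bundle $\mc V^{r,-1}_{g;a}$ of rank
\[
D=\frac{(r+2)(g-1)+n+\sum_i a_i}{r}.
\]
For $r\geq2$ and all $a_i\neq 0$, Chidambaram, Garcia-Failde and Giacchetto \cite{CGG25} define the Theta class $\Theta^r_{g,n}(a)$ as a positive multiple of $(-1)^nf_*c_D(\mc V^{r,-1}_{g;a})$. The case $r=2$ is due to Norbury \cite{Nor23}. For $r=1$ the bundle is the logarithmic tangent bundle of $\Mbar_{g,n}$.

Much is known about these classes. They form a cohomological field theory, satisfy $\mc W$-constraints and give rise to tautological relations \cite{CGG25}. Their integrability is treated in \cite{CGG25,GJZ23}, and the relations follow from Pixton's \cite{GJ26}. The intersection numbers of $\Theta^2$ satisfy Lorentzian inequalities, by work of Huang, Liu, Xu and Zhi described in \cite[section~1.4]{LWX26}. These results concern classes and numbers, and they do not provide sections whose zero loci represent $\Theta^r$.

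\subsection*{Global generation}

It is convenient to write the dual of $\mc V^{r,-1}_{g;a}$ as $\pi_*(\omega\otimes S)$, where $S$ is an $r$-th root of $\omega_{\log}$ on the universal twisted curve (see section~\ref{sec:spin}). We treat all the bundles
\[
E_s=\pi_*(\omega\otimes S^{s}),\qquad s\geq 1 .
\]

\begin{introthm}[Global generation]\label{thm:A}
Let $k$ be an algebraically closed field of characteristic $p>\max(r,2g+n+1)$. For every $s\geq 1$ there is a finite surjective morphism from a projective scheme to $\Mbar^{r,-1}_{g;a}$ under which $E_s$ pulls back to a globally generated vector bundle.
\end{introthm}

The condition $s\geq1$ is necessary. For $s=0$ one gets the Hodge bundle, which in positive characteristic need not even be nef \cite{MB81}.

A vector bundle is called semiample if $\mc O(1)$ is semiample on its projective bundle of rank one quotients. Let $\Delta$ be the boundary divisor of $\Mbar_{g,n}$.

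\begin{introcor}[The logarithmic cotangent bundle]\label{cor:B}
In characteristic $p>2g+n+1$, the bundle $\Omega^1(\log\Delta)$ on $\Mbar_{g,n}$ is semiample, and the ring
\[
\bigoplus_{l\geq0}H^0\bigl(\Mbar_{g,n},\Sym^l\Omega^1(\log\Delta)\bigr)
\]
is finitely generated. In characteristic zero, $\Omega^1(\log\Delta)$ is not semiample on $\Mbar_{g,2}$ for any $g\geq2$.
\end{introcor}

The closest earlier results are Koll\'ar's theorem that the pluricanonical bundles are nef in all characteristics \cite{Kol90}, and Keel's theorem. The latter concerns the line bundles $\psi_i$, which are quotients of $\Omega^1(\log\Delta)$ whenever the $i$-th point can be forgotten. It is an input to our proof.

\subsection*{The Theta classes as cycles}

Nefness of a bundle makes its Chern classes numerically nonnegative, by the theory of Fulton and Lazarsfeld \cite{FL83}, but it does not supply effective representatives. Theorem~\ref{thm:A} does.

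\begin{introthm}[Effective representatives]\label{thm:C}
Let $r\geq2$, let $0<a_i<r$, and let $p>\max(r,2g+n+1)$.
\begin{enumerate}
\item Given finitely many integral closed substacks $W\subset\Mbar_{g,n}$, the class $(-1)^{n+D}\,\Theta^r_{g,n}(a)$ is represented in the rational Chow group by an effective $\Q$-cycle that meets every $W$ properly. This cycle is disjoint from $W$ if and only if $\Theta^r_{g,n}(a)\cdot[W]$ is numerically trivial.
\item For $g\geq1$, Norbury's class $\Theta^2_{g,n}$ is represented by an effective $\Q$-cycle, of dimension $g-1$, all of whose points are stable curves with no component of geometric genus zero.
\end{enumerate}
\end{introthm}

The class $\Theta^2$ vanishes on the strata that have a rational component. Part~(2) explains this in the way that the $p$-rank zero locus explains the vanishing of $\lambda_g$.

\subsection*{The method and its limits}

Keel extends sections from the boundary by raising them to high $p$-th powers. The resulting forms are too degenerate for our purposes, because they may be $p$-th powers along the curves of the family. We use Frobenius on the base only. We show that pluricanonical forms of sufficiently large weight still extend, and we obtain by induction a form with residue one at every node of every stable curve. We then multiply this form by Keel's sections and lower the weight with the Cartier operator.

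Several of the ideas involved are not new. The passage from a closed subset to its thickenings by Frobenius is Keel's. Vanishing theorems for Frobenius pullbacks of vector bundles were studied by Arapura \cite{Ara04}. The trace of Frobenius is a standard source of positivity for direct images \cite{Pat14}, and the degree criterion that we use for its surjectivity goes back to Tango \cite{Tan72}. Non-abelian level structures have been used to simplify the boundary since Looijenga's work \cite{Loo94}.

Three things are not proved here. We do not treat small primes, since the induction uses tameness of the moduli stacks. We do not know whether theorem~\ref{thm:C} holds in characteristic zero. Finally, the method does not reach $\lambda_g\lambda_{g-1}$, which belongs to the excluded case $s=0$, so it gives no new complete families of smooth curves.

\subsection*{Outline of the paper}
\begin{itemize}
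\item Section~\ref{sec:prelim} fixes notation and collects the facts needed about Keel's theorem, Frobenius and the Cartier operator.
\item Section~\ref{sec:forms} proves the extension theorem and constructs the forms with residue one.
\item Section~\ref{sec:separation} shows that, after a base change, sections on a single curve have $p$-th powers that extend to the whole family.
\item Section~\ref{sec:proofs} deduces the three results above.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We work over an algebraically closed field $k$ of characteristic $p>0$, and points are $k$-points. A point of a pointed nodal curve is \emph{special} if it is a node or a marking, and \emph{ordinary} otherwise. We write $\Sigma$ for the sum of the markings and $K=\omega(\Sigma)$ for the log canonical bundle. For even $N$, a section of $K^N$ has a well-defined \emph{residue} at each special point, namely the coefficient of $(dx/x)^N$.

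A \emph{cover} of a stack is a proper surjective morphism to it from a reduced projective scheme. A Deligne--Mumford stack with projective coarse space has a finite cover \cite[proposition~2.6]{Vis89}.

\subsection{Spin curves}\label{sec:spin}

Assume $p\nmid r$. The stack $\Mbar^{r,-1}_{g;a}$ is smooth and proper over $\Z[1/r]$, and $f$ is proper and quasi-finite \cite{Chi08}. Its curves are twisted at the nodes. We also give each marking a stabiliser $\mu_r$, write $\Sigma_i$ for the reduced stacky marking, and set
\[
S=L^{-1}\Bigl(-\sum_i a_i\Sigma_i\Bigr).
\]
Then $S^r\cong K$, the bundle $K$ is pulled back from the coarse curve, and $\omega=K(-\Sigma)$ is the dualising sheaf of the twisted curve.

For $s\geq1$ the bundle $S^{-s}$ has negative degree on every component. Therefore
\[
E_s=\pi_*(\omega\otimes S^s)=(R^1\pi_*S^{-s})^\vee
\]
is a vector bundle whose formation commutes with base change. Since $0\leq a_i<r$, we have $H^1(C,S^{-1})=H^1(C,L)$, so $E_1$ is dual to $\mc V^{r,-1}_{g;a}$.

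\subsection{Keel's theorem}

\begin{theorem}[{\cite[theorem~0.4]{Kee99}; for genus zero see also \cite{Kap93}}]\label{thm:Keel}
In positive characteristic, each line bundle $\psi_i$ on $\Mbar_{h,m}$ is semiample. It has positive degree on every complete irreducible curve that meets $\mc M_{h,m}$.
\end{theorem}

The universal curve over $\Mbar_{h,m}$ is $\Mbar_{h,m+1}$, and $K=\psi_{m+1}$. So $K$ is semiample on the total space of any family of stable pointed curves. The curves that it contracts are described by the next lemma.

\begin{lemma}\label{lem:degzero}
Let $B$ be a smooth connected projective curve, $\mc C\to B$ a family of stable pointed curves, and $z$ a section with $\deg z^*K=0$. Then $z$ is everywhere a marking, or everywhere a node, or everywhere ordinary. In the last case, after a finite cover of $B$, the connected component of the ordinary locus of $\mc C$ that contains $z$ is a product $C^\circ\times B$, and $z$ is a constant section of it.
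\end{lemma}

\begin{proof}
View $z$ as an additional marking and stabilise. After a finite cover, the map from $B$ to the moduli space lifts to the product of moduli spaces indexed by the vertices of the generic dual graph. The class $\psi_z$ comes from the vertex carrying $z$, and the image of $B$ in that factor meets the interior. By theorem~\ref{thm:Keel} this image is a point. After a further cover, the family of curves at that vertex is therefore constant and smooth. If the vertex has type $(0,3)$, we are in one of the first two cases. Otherwise we are in the third.
\end{proof}

\subsection{Perfect sections}

Let $X$ be a reduced Deligne--Mumford stack of finite type, $F$ its absolute Frobenius, and $E$ a vector bundle on $X$. For a point $x$, the map $v\mapsto v\otimes1$ is a bijection from $E_x$ to $(F^{a*}E)_x$.

\begin{definition}
A \emph{perfect section} of $E$ is a function $x\mapsto\sigma(x)\in E_x$ such that, for some $a$, the vectors $\sigma(x)\otimes1$ are the values of a regular section of $F^{a*}E$.
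\end{definition}

Perfect sections form a $k$-vector space. They are preserved by pullback, by maps of vector bundles, and by the semilinear maps induced by homomorphisms $E\to F^{a*}E'$. Any finite set of perfect sections becomes regular after a finite purely inseparable base change.

\begin{lemma}\label{lem:descent}
\begin{enumerate}
\item Let $R'\subset R$ be a finite extension of reduced $k$-algebras of finite type. If $v\in R$ is constant on the fibres of $\Spec R\to\Spec R'$, then $v^{p^j}\in R'$ for all large $j$.
\item A function $x\mapsto\sigma(x)\in E_x$ is a perfect section if its pullback under some finite surjective morphism is one.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Spec R'[v]\to\Spec R'$ is finite and bijective on points, so it is a universal homeomorphism. A power of Frobenius factors through any such map (see \cite[section~1]{Kee99}). This proves (1). Part~(2) follows by trivialising $E$ \'etale locally.
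\end{proof}

\subsection{The Cartier operator}

Let $C$ be a spin curve and $N$ a line bundle on it. The Cartier operator
\[
\Car\colon F_*(K\otimes N^p)\longrightarrow K\otimes N
\]
is $p^{-1}$-linear. In a local coordinate it sends $x^i\,dx/x$ to $x^{i/p}\,dx/x$ if $p\mid i$, and to zero otherwise. It maps $\omega\otimes N^p$ onto $\omega\otimes N$, and it takes $p$-th roots of residues. It also satisfies $\Car(v^p\alpha)=v\,\Car(\alpha)$ for any section $v$ of a line bundle.

On global sections of $\omega\otimes N^p$, the Cartier operator is Serre dual to the Frobenius map $H^1(N^{-1})\to H^1(N^{-p})$. Over the moduli space it is therefore induced by a homomorphism $E_{sp}\to F^*E_s$. In particular it sends perfect sections to perfect sections.

\begin{lemma}\label{lem:Cartier}
Let $p>r$, let $C$ be a spin curve, and fix $s\geq1$ and $d_0\geq0$. If $q=p^a$ is large enough, then for every effective divisor $Z$ of degree at most $d_0$ supported at ordinary points, the map
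\[
\Car^a\colon H^0\bigl(C,\omega\otimes S^{sq}(-Z)\bigr)\longrightarrow H^0(C,\omega\otimes S^s)
\]
is surjective.
\end{lemma}

\begin{proof}
Let $Z'$ be effective and supported at ordinary points. The local formula gives an exact sequence of abelian sheaves
\[
N^p(-Z'-Z'_{\rm red})\xrightarrow{\ d\ }\omega\otimes N^p(-Z')\xrightarrow{\ \Car\ }\omega\otimes N\bigl(-\lfloor Z'/p\rfloor\bigr)\longrightarrow0 .
\]
So $\Car$ is surjective on global sections if the first sheaf has no $H^1$. By duality, this holds if $\omega\otimes N^{-p}(Z'+Z'_{\rm red})$ has negative degree on every component.

Apply this with $N=S^{sp^i}$ and $Z'=\lfloor Z/p^{a-1-i}\rfloor$, for $i=a-1,\dots,0$. On a component where $K$ has degree $e\geq1$, the degree in question is at most
\[
e\,(1-sp^{i+1}/r)+2\deg Z' .
\]
If $Z'=0$, this is negative because $p>r$. If $Z'\neq0$, then $p^{i+1}\geq q/d_0$, and it is negative for large $q$.
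\end{proof}

\section{Pluricanonical forms with residue one}\label{sec:forms}

The goal of this section is the following theorem, which does not involve spin structures.

\begin{theorem}\label{thm:sigma}
Let $p>2g+n+1$, and let $N\geq 2(2g+n)$ be even. The bundle $\pi_*K^N$ on $\Mbar_{g,n}$ has a perfect section $\sigma_N$ such that $\sigma_N(C)$ has residue $1$ at every special point of every stable curve $C$.
\end{theorem}

Throughout the section, $(h,m)$ is a stable pair with $2h+m\leq 2g+n$. We set $X=\Mbar_{h,m}$ and $d=\dim X$. We write $\pi\colon\mc C\to X$ for the universal curve and $\Delta\subset X$ for the boundary divisor. Pullbacks of $\Delta$ are also denoted $\Delta$.

The stack $X$ is tame. Indeed, a curve in $X$ has fewer than $p$ components, and the normalisation of each has fewer than $p$ special points. An automorphism of order $p$ would therefore fix every component and every special point on its normalisation. It would then be trivial on components of genus $0$ or $1$, since $p\geq5$. It would also be trivial on components of genus $h'\geq2$, since these have no automorphism of prime order greater than $2h'+1$ \cite{Hom80}. Thus coherent cohomology on $X$, and on stacks representable over $X$, can be computed on coarse spaces.

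\subsection{A resolution along the relative Frobenius}

For $q=p^a$, let $\mc C^{(a)}\to X$ be the pullback of $\mc C$ under $F^a$, and let $\Phi\colon\mc C\to\mc C^{(a)}$ be the relative Frobenius. A line bundle $M$ on $\mc C$ has a pullback $M^{(a)}$ to $\mc C^{(a)}$, and $\Phi^*M^{(a)}=M^q$. The morphism $\Phi$ is finite, but it is not flat at the nodes.

\begin{lemma}\label{lem:resolution}
There is an exact sequence
\[
\cdots\longrightarrow\Phi_*\mc G_1\longrightarrow\Phi_*\mc G_0\longrightarrow\mc O_{\mc C^{(a)}}\longrightarrow0
\]
in which $\mc G_j$ is an iterated extension of line bundles $K^{-i}$ with $0\leq i\leq(j+1)q$.
\end{lemma}

\begin{proof}
\'Etale locally, $\mc C$ is \'etale over one of three standard families: $\mathbb G_m$ with coordinate $x$, the affine line with marking $x=0$, or the node $xy=t$. Let $\mu_q$ act by $x\mapsto\zeta x$ and $y\mapsto\zeta^{-1}y$. This group is infinitesimal, so the action lifts uniquely to any scheme $U$ \'etale over a standard family. The invariant functions on $U$ are the functions on $U^{(a)}$. This is clear for the standard families, and follows for $U$ by \'etale base change.

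The action groupoid $\mu_q\times U$ is the $(q-1)$-st infinitesimal neighbourhood of the logarithmic diagonal \cite[section~5]{Kat89}, with $\zeta=x'/x$ the ratio of the coordinates on the two factors. This description is intrinsic, so the local groupoids glue to a groupoid $p_1,p_2\colon P\rightrightarrows\mc C$. The ideal $I=(\zeta-1)$ of the diagonal satisfies $I^q=0$ and $I^i/I^{i+1}\cong K^i$ for $i<q$.

Locally, a $P$-equivariant sheaf is a $\Z/q$-graded module. Taking invariants is therefore an exact functor to sheaves on $\mc C^{(a)}$. For any vector bundle $\mc W$, the coinduced bundle $p_{1*}p_2^*\mc W$ is equivariant. If $\mc U$ is an equivariant bundle, the invariants of $(p_{1*}p_2^*\mc W)\otimes\mc U$ are $\Phi_*(\mc W\otimes\mc U)$.

Put $\mc B=p_{1*}p_2^*K^{1-q}$, and define locally the equivariant homomorphism
\[
\tau\colon\mc B\longrightarrow\mc O_{\mc C},\qquad \sum_{i=0}^{q-1}f_i\,\zeta^i\,(dx'/x')^{1-q}\longmapsto f_0 .
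\]
On the ordinary locus, $\Phi$ is flat and $P=\mc C\times_{\mc C^{(a)}}\mc C$. There $\tau$ is the pullback of the iterated relative Cartier operator $\Phi_*K^{1-q}\to\mc O_{\mc C^{(a)}}$. The ordinary locus is dense, so $\tau$ is independent of the chart.

In characteristic $p$ we have $(\zeta-1)^{q-1}=1+\zeta+\dots+\zeta^{q-1}$. Hence $\tau$ maps $I^{q-1}\mc B$ isomorphically onto $\mc O_{\mc C}$. Its kernel $\mc K$ is thus an equivariant bundle, isomorphic as a vector bundle to $\mc B/I^{q-1}\mc B$. It is an iterated extension of $K^{-1},\dots,K^{1-q}$.

Now take invariants in the exact sequences
\[
0\longrightarrow\mc K^{\otimes(j+1)}\longrightarrow\mc B\otimes\mc K^{\otimes j}\longrightarrow\mc K^{\otimes j}\longrightarrow0
\]
and splice them. This proves the lemma with $\mc G_j=K^{1-q}\otimes\mc K^{\otimes j}$.
\end{proof}

\subsection{Extension from the boundary}

Set $A=K^{m+1}(-\Sigma)$. This bundle is not ample in general, and its powers can have higher cohomology. That cohomology is, however, controlled by the boundary in a uniform way.

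\begin{lemma}\label{lem:prozero}
For every $b\geq0$ there are $b'\geq b$ and $q_0$ with the following property. If $\mc F$ is an iterated extension of line bundles $A^q\otimes K^i$ with $q\geq q_0$ and $i\geq0$, then the map
\[
H^l\bigl(\mc C,\mc F(-b'\Delta)\bigr)\longrightarrow H^l\bigl(\mc C,\mc F(-b\Delta)\bigr)
\]
is zero for all $l>0$.
\end{lemma}

\begin{proof}
The bundle $K(-\Sigma_i)$ is the pullback of a cotangent line under the map that forgets the $i$-th marking. Hence $A=K\otimes\bigotimes_iK(-\Sigma_i)$ is semiample. It has positive degree on every complete irreducible curve not contained in $\pi^{-1}\Delta$. For curves not contained in $\Sigma$ this follows from theorem~\ref{thm:Keel} applied to $K$. For curves in $\Sigma_i$ it follows from the same theorem and $A|_{\Sigma_i}=\psi_i$.

The contraction of the coarse space defined by $A$ is therefore an isomorphism away from $\pi^{-1}\Delta$. Fix an ample line bundle $H$ on the coarse space. For a suitable $c$, the bundle $A^c$ descends to the coarse space, and the base ideal $\mathfrak b$ of $A^c\otimes H^{-1}$ is cosupported in $\pi^{-1}\Delta$. Let $\nu\colon\mc C'\to\mc C$ be the blow-up of $\mathfrak b$, with exceptional divisor $G$. Then $\mc C'$ is closed in the product of $\mc C$ with a projective space. The bundle $A'=\nu^*A^c(-G)$ is the restriction of $H\boxtimes\mc O(1)$, so it is ample on the coarse space of $\mc C'$.

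Fujita's vanishing theorem \cite{Fuj83} holds in every characteristic. It says that a fixed coherent sheaf, twisted by a large power of an ample bundle and by any nef line bundle, has no higher cohomology. Powers of $A$ and $K$ descend to nef line bundles on the coarse space. Applying the theorem to finitely many sheaves, we find that for large $t$
\[
H^l\bigl(\mc C',A'^{\,t}\otimes\nu^*(A^\alpha\otimes K^i)(-b\Delta)\bigr)=0\qquad\text{for all } l>0,\ \alpha\geq0,\ i\geq0 .
\]
For large $t$ we also have $R\nu_*\mc O(-tG)=\mathfrak b^t$. Fix such a $t$ and put $q_0=ct$. Then $\mathfrak b^t\otimes\mc F(-b\Delta)$ has no higher cohomology, since this holds for each graded piece of $\mc F$.

Choose $b'$ with $\mc O(-(b'-b)\Delta)\subset\mathfrak b^t$. The map in the statement then factors through a zero group.
\end{proof}

Assume from now on that $N\geq m+d+2$, and put $M=K^N(-\Sigma)=\omega\otimes K^{N-1}$. Since $R^1\pi_*M=0$, the forms with residue $1$ at every marking make up an affine subbundle $T\subset\pi_*K^N$. It is a torsor under $\pi_*M$.

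\begin{proposition}[Extension]\label{prop:extension}
Every perfect section of $T$ over $\Delta$ extends to a perfect section of $T$ over $X$.
\end{proposition}

\begin{proof}
We first show that there is an integer $c\geq1$, independent of $a$, such that
\begin{equation}\label{eq:zero}
H^1\bigl(X,(F^{a*}\pi_*M)(-c\Delta)\bigr)\longrightarrow H^1\bigl(X,(F^{a*}\pi_*M)(-\Delta)\bigr)
\end{equation}
is zero for all large $a$. By base change and the Leray spectral sequence, these two groups are $H^1(\mc C^{(a)},M^{(a)}(-c\Delta))$ and $H^1(\mc C^{(a)},M^{(a)}(-\Delta))$.

Tensor the resolution of lemma~\ref{lem:resolution} with $M^{(a)}$. This gives exact sequences
\[
0\longrightarrow\mc Z_{j+1}\longrightarrow\Phi_*\mc F_j\longrightarrow\mc Z_j\longrightarrow0,\qquad \mc Z_0=M^{(a)},\quad \mc F_j=M^q\otimes\mc G_j .
\]
The graded pieces of $\mc F_j$ are $A^q\otimes K^{q(N-m-1)-i}$ with $i\leq(j+1)q$. For $j\leq d$ the exponent of $K$ is nonnegative. So lemma~\ref{lem:prozero} applies to $\mc F_0,\dots,\mc F_d$ when $a$ is large.

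We prove the following claim by descending induction on $j$: for every $b$ there is $b'\geq b$ such that
\[
H^{j+1}(\mc Z_j(-b'\Delta))\longrightarrow H^{j+1}(\mc Z_j(-b\Delta))
\]
is zero for all large $a$. For $j=d+1$ the groups vanish for dimension reasons.

Let $j\leq d$. Given $b$, let $b_1$ be the integer provided by lemma~\ref{lem:prozero}. Let $b'$ be the integer provided by the claim for $j+1$ and $b_1$. Take a class in $H^{j+1}(\mc Z_j(-b'\Delta))$. Its image at level $b_1$ is killed by the connecting homomorphism, so it comes from $H^{j+1}(\mc F_j(-b_1\Delta))$. Its image at level $b$ is then zero. This proves the claim, and the case $j=0$, $b=1$ is \eqref{eq:zero}.

Now let $\sigma$ be a perfect section of $T$ over $\Delta$. It is a regular section of $F^{a_0*}T$ over $\Delta$ for some $a_0$. Pulling back by $F^{a_1}$ gives a section of $F^{a*}T$, with $a=a_0+a_1$, over the thickening $p^{a_1}\Delta$. Take $a_1$ so large that $p^{a_1}\geq c$ and \eqref{eq:zero} is zero.

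The obstruction to extending the section from $\Delta$ to $X$ lies in the target of \eqref{eq:zero}. It is the image of the obstruction to extending from $c\Delta$, so it vanishes.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of theorem~\ref{thm:sigma}]
If $2h+m\leq2g+n$, then $m+d+2=3h+2m-1\leq N$. By induction on $d$, we construct a perfect section $\sigma$ of $\pi_*K^N$ on each such $\Mbar_{h,m}$ with the following properties:
\begin{enumerate}
\item it is invariant under permutations of the markings;
\item it has residue $1$ at every special point;
\item on the normalisation $C_v$ of each component of $C$, marked by its special points, the form $\sigma(C)$ restricts to $\sigma(C_v)$.
\end{enumerate}

For a singular curve $C$, the forms $\sigma(C_v)$ are already defined. By (1) they do not depend on an ordering of the special points. They glue to a form $\sigma(C)$, because they have residue $1$ and $N$ is even.

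By (3) for the smaller spaces, the pullback of this function under each gluing map is assembled from the perfect sections already constructed. The gluing maps are finite and cover $\Delta$. Lemma~\ref{lem:descent}(2) therefore shows that $\sigma$ is a perfect section of $T$ over $\Delta$.

Extend it by proposition~\ref{prop:extension}, and average over the permutations of the markings, which is possible since $p>m$. Averaging changes neither the residues at the markings nor the values on $\Delta$.
\end{proof}

\section{Extending powers of sections from one curve}\label{sec:separation}

The contraction defined by $K$ may identify different points of the same curve. The root $S$ may also have monodromy along the contracted fibres. This section removes both phenomena by base change. We assume that $p$ is odd and does not divide $r$.

\subsection{Nodes}

\begin{lemma}\label{lem:nodes}
Let $\mc C\to X$ be a family of stable pointed curves over a projective variety. After a finite surjective base change, distinct nodes of any one fibre lie on distinct connected components of the nodal locus of the family.
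\end{lemma}

\begin{proof}
It suffices to treat the universal family over $\Mbar_{h,m}$. Let $\Pi$ be the fundamental group of a surface of genus $h$ with $m$ punctures. Let $\alpha,\beta$ be disjoint, non-isotopic simple closed curves, neither trivial nor peripheral.

The quotient of $\Pi$ by the normal closure of $\alpha$ is the fundamental group of the surface pinched along $\alpha$. It is a free product of orientable surface groups and free groups, so it is residually a finite $2$-group \cite{Gru57,Bau62}. The image of $\beta$ in it is nontrivial unless $\beta$ bounds a one-holed torus containing $\alpha$, and in that case we exchange the two curves. So some finite $2$-group quotient of $\Pi$ kills exactly one of $\alpha,\beta$.

There are finitely many such pairs up to homeomorphism. Hence there is a finite $2$-group $G$, a quotient of $\Pi$ by a characteristic subgroup, in which every such pair generates non-conjugate cyclic subgroups.

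The stack of balanced twisted $G$-covers is smooth and proper over $\Z[1/2]$. It is flat, proper and quasi-finite over $\Mbar_{h,m}$, and its deformation spaces are those of the underlying twisted curves \cite[section~3]{ACV03}. Let $\mathfrak B$ be its connected component containing the complex cover given by $\Pi\to G$. Each node of a curve in $\mathfrak B$ determines a conjugacy class of inertia subgroups of $G$. This class is locally constant along the nodal locus.

Over $\mathbb C$, inertia groups are generated by vanishing cycles. Distinct nodes of a curve thus have distinct classes on the geometric component we started from, and also on its Galois conjugates. A point in characteristic $p$ lifts to characteristic zero with all its nodes, so the same holds there. Base change to a finite cover of $\mathfrak B_k$ proves the lemma.
\end{proof}

\subsection{The extension property}

\begin{proposition}\label{prop:separation}
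Let $x$ be a point of a connected component $\mathfrak M$ of $\Mbar^{r,-1}_{g;a}$. There is a cover $X\to\mathfrak M$, with twisted curve $\mc C\to X$, that has the following property. If $C$ is the fibre over a point above $x$, and $v\in H^0(C,S^l(-\Sigma))$ with $l\geq1$, then for all large $j$ the section $v^{p^j}$ extends to a section of $S^{lp^j}(-\Sigma)$ on $\mc C$.
\end{proposition}

\begin{proof}
Start with a finite cover $X\to\mathfrak M$. We replace $X$ several times by a cover, always chosen integral and normal. The properties arranged at each stage persist under the later replacements.

\smallskip
\emph{Step 1: auxiliary sections.} On each component of the curve $x$, choose an ordinary point that is fixed by no nontrivial automorphism of the ordinary locus of that component. This is possible because the automorphism group is finite.

Let $\varphi$ be the contraction, with connected fibres, that $K$ defines on the coarse family. The special points of the family have finite image under $\varphi$. By lemma~\ref{lem:degzero}, no ordinary point maps to this finite set. So for large and divisible $M_0$ there is a section $u$ of $K^{M_0}$ with three properties:
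\begin{itemize}
\item it vanishes at the chosen points, in the finitely many fibres above $x$;
\item it vanishes at no special point of any fibre;
\item it vanishes identically on no component of any fibre.
\end{itemize}
The last property holds for a general section with the first two, because the number of conditions imposed by vanishing on a curve tends to infinity with $M_0$, uniformly in the curve.

The zero scheme of $u$ is finite over $X$. After a finite cover, it is set-theoretically the union of distinct sections $z_1,\dots,z_e$ of the ordinary locus. Each $z_i^*S$ is semiample. After adjoining roots of sections that generate one of its powers, we may assume that it is globally generated.

\smallskip
\emph{Step 2: the nodes.} Write $rM_0=p^bM'$ with $p\nmid M'$. Over the open set $U=\{u\neq0\}\subset\mc C$, the equation $w^{M'}=u$, for $w\in S^{p^b}$, defines a $\mu_{M'}$-torsor $Q$.

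The stack of twisted $\mu_{M'}$-covers is proper \cite{ACV03}. After an alteration of $X$, the generic fibre of $Q$ therefore extends to an admissible cover $P\to\mc C^+$. Here $\mc C^+$ is the stable model of the coarse curve with the $z_i$ as additional markings. The $z_i$ are ordinary, so $\mc C^+$ agrees with the coarse curve of $\mc C$ over $U$. Over $U$, the scheme $P$ and the coarse space of $Q$ are both normal and finite, with the same generic fibre. Hence they coincide.

After a finite cover, $P$ is a disjoint union of families of stable pointed curves, marked by the preimages of the markings of $\mc C^+$. Apply lemma~\ref{lem:nodes} to them. We may then assume that two distinct points of $Q$ lying over nodes of the same fibre belong to different connected components of the restriction of $Q$ to the nodal locus.

\smallskip
\emph{Step 3: separation.} Let $\V$ be the total space of $S^{-1}$ on $\mc C$, and let $\mc A=\bigoplus_{l\geq0} H^0(\mc C,S^l)$ be its ring of functions. Since $S$ is semiample, $\mc A$ is finitely generated, and $\V\to\Spec\mc A$ is proper with connected fibres. The zero section is one of these fibres.

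Let $C$ be a fibre of $\mc C$ above $x$. Let $\xi,\xi'$ be nonzero points of $\V|_C$ with the same image in $\Spec\mc A$. We claim that either both lie over markings, or $\xi=\xi'$.

The two points are joined by a chain of smooth projective curves $B$ mapping to the complement of the zero section. On each $B$ the bundle $S$ is trivial, so lemma~\ref{lem:degzero} applies. The chain therefore lies entirely over markings, entirely over nodes, or entirely over ordinary points.

Suppose that it lies over nodes. The function $u$ is a nonzero constant on the chain, and after scaling we may take this constant to be $1$. The map $\xi\mapsto\xi^{-p^b}$ from $\{u=1\}\subset\V$ to $Q$ is bijective on points. Step~2 then gives $\xi=\xi'$.

Suppose that it lies over ordinary points. After a finite cover of each $B$, the component over which it lies forms a product $C^\circ\times B$, and $B$ lies over a constant section. The pullback of $S$ to this product differs from a constant root of $K$ by a $\mu_r$-torsor. The map $B\to\V$ trivialises this torsor along the constant section. By the K\"unneth formula, the torsor is pulled back from $C^\circ$. So the pullback of $\V$ is a product $\V^\circ\times B$, in which our curve is a constant section. This defines a transport isomorphism between the fibres over any two points of $B$.

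Regular functions on $\V^\circ\times B$ are constant along $B$. This has two consequences. First, a section $z_i$ that meets $C^\circ\times B$ is contained in it and is constant, because it lies in the zero set of $u$, which is a fixed finite subset of $C^\circ$. Second, transport along such a $z_i$ preserves every section of $z_i^*S$, viewed as a linear function on $z_i^*\V$.

Compose the transports along the chain. We obtain a linear isomorphism $\gamma$ between the restrictions of $\V$ to the ordinary loci of two components of $C$, with $\gamma(\xi)=\xi'$. The point chosen in step~1 on the first component lies on some $z_i$, so $\gamma$ fixes it. Hence the two components are equal, and $\gamma$ covers the identity. As $\gamma$ preserves $u$, it is multiplication by a root of unity. This root is $1$, because $z_i^*S$ is globally generated. Thus $\xi=\xi'$, and the claim is proved.

\smallskip
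\emph{Step 4: conclusion.} The ring $R=\bigoplus_{l\geq0}H^0(C,S^l)$ is reduced, and it is finite over the image of $\mc A$. Its spectrum is the coarse space of $\V|_C$ with the zero section contracted. The function $v\in R$ vanishes at the vertex and over the markings. By step~3, it is constant on the fibres of $\Spec R\to\Spec\mc A$.

Lemma~\ref{lem:descent}(1) shows that $v^{p^j}$ extends to a section of $S^{lp^j}$ on $\mc C$ for all large $j$. Each marking $\Sigma_i\subset\mc C$ is proper, reduced and connected, and $S^r$ is trivial on it. The extension vanishes at one point of $\Sigma_i$, so it vanishes along all of $\Sigma_i$.
\end{proof}

\section{Global generation and the Theta classes}\label{sec:proofs}

\subsection{Global generation}

\begin{proof}[Proof of theorem~\ref{thm:A}]
Fix a connected component $\mathfrak M$ and a point $x$ of it. We first find a cover of $\mathfrak M$ on which perfect sections generate $E_s$ at every point above $x$.

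Suppose that the curve $x$ has a special point, so that each of its components has one. Take the cover $X$ of proposition~\ref{prop:separation}, and let $C$ be a fibre above $x$. Choose $q=p^a>r$ as in lemma~\ref{lem:Cartier}, with $d_0=2(2g-2+n)$. Put
\[
\Lambda=H^0\bigl(C,S^{sq-r}(-\Sigma)\bigr).
\]
Apply proposition~\ref{prop:separation} to a basis of $\Lambda$. Since taking $p$-th powers is additive, we obtain a single $j$ such that, for every $v\in\Lambda$, the section $v^{p^j}$ extends to a section $\tilde v$ of $S^{(sq-r)p^j}(-\Sigma)$ on $\mc C$.

Enlarge $j$ so that the even number $N=1+p^j$ is at least $2(2g+n)$. Let $\sigma_N$ be the form of theorem~\ref{thm:sigma}, pulled back to $X$. We have
\[
K^{1+p^j}\otimes S^{(sq-r)p^j}(-\Sigma)=\omega\otimes S^{sqp^j}.
\]
So $\tilde v\,\sigma_N$ is a perfect section of $E_{sqp^j}$, and $\Car^{a+j}(\tilde v\,\sigma_N)$ is a perfect section of $E_s$. Its value on $C$ is
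\begin{equation}\label{eq:value}
\Car^{a+j}\bigl(v^{p^j}\sigma_N(C)\bigr)=\Car^a(v\,\rho),\qquad\text{where}\quad \rho=\Car^j\sigma_N(C)\in H^0(C,K^2).
\end{equation}

The form $\rho$ has residue $1$ at every special point. Hence it vanishes identically on no component, and its divisor $Z$ is supported at ordinary points and has degree $d_0$. It follows that
\[
\rho\cdot\Lambda=H^0\bigl(C,\omega\otimes S^{sq}(-Z)\bigr).
\]
By lemma~\ref{lem:Cartier}, the values \eqref{eq:value} fill out $H^0(C,\omega\otimes S^s)$. Although $\rho$ depends on $j$, the choice of $q$ used only the degree of $Z$.

Suppose now that $n=0$ and $x$ is smooth. Take any finite cover $X\to\mathfrak M$, and a fibre $C$ above $x$. By theorem~\ref{thm:Keel}, the contraction defined by $K$ is an isomorphism near $C$. By Serre vanishing on its target, every section of $S^l$ on $C$ extends to $\mc C$ once $l$ is large. Take $l=r+sq$ with $q=p^a$ large, and apply $\Car^a$ and lemma~\ref{lem:Cartier} with $Z=0$.

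In both cases, the locus in $X$ where perfect sections fail to generate is closed. Its image in $\mathfrak M$ is closed and does not contain $x$. Finitely many of these images have empty intersection. On the reduced fibre product of the corresponding covers, perfect sections therefore generate $E_s$ everywhere. Finitely many of them suffice, and they become regular after a purely inseparable base change.

We now have a cover $X\to\mathfrak M$ on which $E_s$ is globally generated. Let $X\to X'\to\mathfrak M$ be its Stein factorisation. The bundle has the same sections on $X'$ as on $X$, so it is globally generated on $X'$. A finite cover of $X'$ proves the theorem.
\end{proof}

\subsection{The logarithmic cotangent bundle}

\begin{proof}[Proof of corollary~\ref{cor:B}]
For $r=s=1$ we have $E_1=\pi_*(\omega^2(\Sigma))=\Omega^1(\log\Delta)$. By theorem~\ref{thm:A}, the bundle $\mc O(1)$ on $\mathbb P(E_1)$ becomes globally generated on a finite cover. The coarse space of $\mathbb P(E_1)$ is normal, so taking norms shows that $\mc O(1)$ is semiample. Its section ring is therefore finitely generated.

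The forgetful map $\Mbar_{g,2}\to\Mbar_{g,1}$ is logarithmically smooth, so $\psi_2$ is a quotient of $\Omega^1(\log\Delta)$. A quotient of a semiample bundle is semiample. The fibre of $\Mbar_{g,2}\to\Mbar_g$ over a smooth curve $C$ is $C\times C$, and there $\psi_2$ is the pullback of $\omega_C$ from the second factor, twisted by the diagonal. In characteristic zero and for $g\geq2$, this line bundle is not semiample \cite[theorem~3.0]{Kee99}.
\end{proof}

\subsection{Cycles representing the Theta classes}

\begin{proof}[Proof of theorem~\ref{thm:C}]
For each connected component of $\Mbar^{r,-1}_{g;a}$, choose an integral finite cover $X$ on which $E_1$ is globally generated. A general section of a globally generated bundle of rank $D$ vanishes in pure codimension $D$, or nowhere, on each of any finite number of given subvarieties. This is a dimension count and holds in every characteristic. Apply it to $X$ and to the irreducible components of the preimages of the $W$.

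The zero scheme of such a section supports an effective cycle of class $c_D(E_1)\cap[X]$. Push it forward to $\Mbar_{g,n}$, divide by the degree of $X$ over its component, and sum over the components. The result is an effective $\Q$-cycle $Z$ of class
\[
f_*c_D(E_1)=(-1)^Df_*c_D(\mc V^{r,-1}_{g;a}),
\]
which is a positive rational multiple of $(-1)^{n+D}\Theta^r_{g,n}(a)$. The covers are finite, so $Z$ meets every $W$ properly.

The stack $\Mbar_{g,n}$ is smooth, so $Z\cdot W$ is a positive combination of the components of $Z\cap W$. Its degree against an ample class vanishes exactly when the intersection is empty. This proves (1).

For (2), take $r=2$ and all $a_i=1$. Then $D=2g-2+n$, the sign is positive, and $Z$ has dimension $g-1$. Let $W$ run over the closures of the strata whose dual graph has a vertex of genus zero.

Over $\mathbb C$, the classes $\Theta^2$ form a rank one cohomological field theory \cite{Nor23,CGG25}. The pullback of $\Theta^2_{g,n}$ to a stratum is therefore the product of the classes at its vertices. At a vertex of type $(0,m)$ the class has degree $m-2>\dim\Mbar_{0,m}$, so it vanishes. Hence $\Theta^2_{g,n}\cdot[W]$ has degree zero over $\mathbb C$.

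The moduli stacks, the strata, the bundle $E_1$ and an ample class are all defined over $\Z[1/2]$. So this degree is also zero in characteristic $p$. By the proof of (1), $Z$ is disjoint from every such $W$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:A} gives a morphism from a finite cover of $\Mbar^{r,-1}_{g;a}$ to a Grassmannian. Preimages of general translates of Schubert varieties have the expected dimension in every characteristic. So the proof of theorem~\ref{thm:C}(1) applies to the pushforward of any Schur class of any $E_s$. In particular it applies, up to sign, to every homogeneous part of the Chiodo class $f_*c(\mc V^{r,-1}_{g;a})$.
\end{remark}

\end{document}
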